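# Finite energy well-posedness for the time-dependent Hartree–Fock equation of infinite Coulomb systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** In mean-field theory, the electrons of a solid or a plasma are described by a density matrix that does not vanish at infinity. We prove that the three-dimensional time-dependent Hartree–Fock equation, with the Coulomb interaction in both the direct and the exchange term, is globally well-posed for arbitrarily large perturbations of such a stationary state. No spectral gap, symmetry or stability of this state is required. The result covers the electron gas at zero and positive temperature and crystals, metallic or insulating. It extends to crystals with moving extended nuclei. The flow is constructed in a curved energy space, and an affine Hilbert–Schmidt space would not do: if one electron is added to the Fermi sea, the perturbation is Hilbert–Schmidt only at multiples of half the plasma period.

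## 1. Introduction

We consider the Cauchy problem for the time-dependent Hartree–Fock equation on $\mathbb R^3$,

$$i\partial_t\gamma=[-\Delta+V_0+V-\kappa X_\gamma,\ \gamma],\qquad -\Delta V=4\pi(\rho_\gamma-\rho_0).\tag{1.1}$$

The unknown is an operator $0\le\gamma\le1$ on $L^2(\mathbb R^3)$, spin being omitted. Its density is $\rho_\gamma(x)=\gamma(x,x)$, and the exchange operator $X_\gamma$ has kernel $\gamma(x,y)/|x-y|$. Any $\kappa\in\mathbb R$ is allowed: $\kappa=1$ is the Hartree–Fock model and $\kappa=0$ the Hartree model.

The condition at infinity is prescribed by a stationary state $\gamma_0$ with infinitely many particles, density $\rho_0$ and total electrostatic potential $V_0$. Setting

$$H=-\Delta+V_0,\qquad X_0=X_{\gamma_0},\qquad h_0=H-\kappa X_0,$$

the relative Hamiltonian is formally

$$\mathcal H(\gamma)=\operatorname{tr}h_0(\gamma-\gamma_0)+\frac1{8\pi}\int|\nabla V|^2-\frac\kappa2\iint\frac{|(\gamma-\gamma_0)(x,y)|^2}{|x-y|}.\tag{1.2}$$

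Equation (1.1) is the basic mean-field model for electrons in bulk matter. Its Cauchy theory faces two obstacles.

First, $\mathcal H$ has no sign in general. This is so for two-stream states and, once exchange is present, even for the Fermi sea [Ov].

Second, the Coulomb force has long range. For the Fermi sea, the squared Hilbert–Schmidt norm of the source term $[V,\gamma_0]$ is comparable to $\int|\hat V(k)|^2\min(|k|,1)\,dk$. This diverges for the potential of a single charge.

We overcome both obstacles with ideas developed by Antonelli, Hientzsch and Marcati [AHM] for scalar Schrödinger equations with non-vanishing conditions at infinity.

### 1.1. Previous well-posedness results

For finitely many electrons, global well-posedness goes back to [CG, BDF]. The coupling with classical nuclei is treated in [CL].

At positive density, Lewin and Sabin [LS] proved global well-posedness around the Fermi sea and thermal states for $\kappa=0$ and interaction potentials in $L^1\cap L^\infty$. Contact interactions were reached in [CHP] and finite measures in [HH]. De Suzzoni [dS] rewrote the Hartree equation as an equation for a random field and applied energy methods to it. Small perturbations with a short-range exchange term are studied in [CDSM]. All these results exclude the Coulomb potential, for which the linearized Hartree equation is analyzed in [NY].

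The closest nonlinear results with Coulomb forces are those of Cancès and Stoltz [CS], for insulating crystals without exchange, and of Hainzl, Lewin and Sparber [HLS], for the Dirac sea with an ultraviolet cutoff. Both rely on a spectral gap. For moving ions, Komech and Kopylova [KK] treat the linearized dynamics of an infinite Schrödinger–Poisson crystal.

To our knowledge, the nonlinear Cauchy problem (1.1) has remained open for the electron gas and for metals, even when $\kappa=0$, and for all crystals when $\kappa\neq0$.

### 1.2. Local well-posedness results

**Assumption 1.1.** The potential $V_0$ is real and uniformly locally square integrable, $0\le\gamma_0\le1$, and

- (A1) $\gamma_0$ maps $L^2$ into $H^2$;
- (A2) $h_0$ commutes with $\gamma_0$, and $h_0^8\gamma_0$ is bounded.

By (A1) and Lemma 2.1, $X_0$ is bounded. Hence $h_0$ is self-adjoint on $H^2$.

**Example 1.2.** The following states are admissible.

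1. The electron gas: $V_0=0$ and $\gamma_0=g(-i\nabla)$, for any measurable $0\le g\le1$ with $g(p)\le C\langle p\rangle^{-16}$. This includes the Fermi sea and the Fermi–Dirac states.
2. The ground states of periodic crystals [CLL, CDL, GL], for which $\gamma_0$ is a spectral projector of $h_0$. The nuclei may be point charges, and the Fermi level need not lie in a gap.

We describe states through their orbitals, which is the device of [dS] in another form. Let $\mathfrak h=L^2\oplus L^2$, with an orthonormal basis $(e_n)$. We identify a bounded operator $\psi:\mathfrak h\to L^2$ with the sequence of functions $\psi_n=\psi e_n$. Then $\psi\psi^*$ has kernel $\sum_n\psi_n(x)\overline{\psi_n(y)}$ and density $|\psi|^2=\sum_n|\psi_n|^2$. Put $\Psi_0=(\sqrt{\gamma_0},0)$, so that $\Psi_0\Psi_0^*=\gamma_0$. The admissible phases form the Banach space

$$\mathcal B=\{\phi\in L^6(\mathbb R^3;\mathbb R):\ \nabla\phi\in L^2,\ \operatorname{supp}\hat\phi\subset\{|k|\le1\}\},\qquad\|\phi\|_{\mathcal B}=\|\nabla\phi\|_2 .$$

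The *energy space* $\mathbb E$ consists of the operators $0\le\gamma\le1$ with $\rho_\gamma-\rho_0\in\dot H^{-1}$ that have a representation

$$\gamma=\psi\psi^*,\qquad\psi=e^{-i\phi}\Psi_0+u,\qquad(\phi,u)\in\mathcal B\times H^1(\mathbb R^3;\ell^2).\tag{1.3}$$

We set

$$\mathcal E(\phi,u)=\|u\|_{H^1}^2+\|\nabla\phi\|_2^2+\|\nabla V\|_2^2,$$

and let $\mathcal E(\gamma)$ be the infimum over all representations. Proposition 2.4 shows that $\mathbb E$ contains every trace-class perturbation of $\gamma_0$ with finite kinetic energy that respects $0\le\gamma\le1$.

We write $\gamma\in C(I;\mathbb E)$ if $\rho_\gamma-\rho_0\in C(I;\dot H^{-1})$ and $\gamma$ has some representation that is continuous in time. Then $V-\kappa X_\gamma$ is a continuous family of bounded self-adjoint operators (Section 2.4), so $H+V-\kappa X_\gamma$ has a unitary propagator $\mathcal U(t)$. We call $\gamma$ a *solution* of (1.1) if $\gamma(t)=\mathcal U(t)\gamma(0)\mathcal U(t)^*$.

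**Theorem 1.3.** *Under Assumption 1.1, equation (1.1) is locally well-posed in $\mathbb E$. More precisely:*

1. *For $\gamma^0\in\mathbb E$ with $\mathcal E(\gamma^0)<R$, there is a solution $\gamma\in C([-T,T];\mathbb E)$ with $\gamma(0)=\gamma^0$, where $T=T(R)>0$.*
2. *On any interval $I\ni0$, there is at most one such solution in $C(I;\mathbb E)$.*
3. *Given two initial representations with $\mathcal E<R$, the solutions have representations extending them for which*
$$d(t)=\|u_1-u_2\|_{H^1}+\|\nabla(\phi_1-\phi_2)\|_2+\|\nabla(V_1-V_2)\|_2$$
*satisfies $d(t)\le C(R,T)\,d(0)$ on $[-T,T]$.*

### 1.3. Global well-posedness results

Our main result needs no further hypothesis.

**Theorem 1.4.** *Under Assumption 1.1, every $\gamma^0\in\mathbb E$ generates a unique global solution $\gamma\in C(\mathbb R;\mathbb E)$. There is $C$, depending only on $V_0,\gamma_0,\kappa$, such that*

$$\mathcal E(\gamma(t))\le Ce^{C|t|}\,\mathcal E(\gamma^0),\qquad t\in\mathbb R.$$

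*Statement (3) of Theorem 1.3 holds for every $T$.*

The next theorem shows that the phase in (1.3) cannot be dropped.

**Theorem 1.5.** *Let $V_0=0$ and $\gamma_0=\mathbf 1(|{-i\nabla}|\le k_F)$, and let $\omega=\sqrt{8\pi\rho_0}$ be the plasma frequency. Let $0\le\gamma^0=\gamma_0+R\le1$, where $\langle\nabla\rangle R\langle\nabla\rangle$ is trace class and $\operatorname{tr}R\ne0$. Then $\gamma(t)-\gamma_0$ is Hilbert–Schmidt if and only if $\omega t\in\pi\mathbb Z$.*

We make no claim about stability for large times. Nor do we claim that $\mathbb E$ contains all the states of finite relative energy considered in [LS].

Let us describe the method. We take two ideas from [AHM]:

- One works in a curved space, whose elements are a bounded profile with a slowly varying phase plus an $H^1$ function. This goes back to Gérard [Ge].
- A sign-indefinite Hamiltonian is made coercive by adding a non-conserved $L^2$ quantity, and the sum is controlled by Gronwall's lemma. This goes back to [KOPV]; see [At] for a related recent argument.

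The new point is that the phase is an unknown, driven by the long-wave part of $V$. In this partial temporal gauge the background feels the field $\nabla V$, which the energy controls, instead of $V$. A gauge-covariant choice of the kinetic energy removes the terms quadratic in $\nabla\phi$ from the differential inequality. The Pauli principle $\gamma\le1$ makes the exchange terms linear. The resulting Gronwall inequality is linear, whatever the size of the data.

### 1.4. Moving nuclei

Let $(R_a)$ be a uniformly separated family of points. The $a$-th nucleus has mass $m_a$, and its charge density at rest is $\sigma_a\in C_c^2(B(R_a,r_0))$. We assume that $\|\sigma_a\|_{C^2}$, $m_a$ and $1/m_a$ are bounded, and that the nuclei are in equilibrium: $\int V_0\nabla\sigma_a=0$. For displacements $q=(q_a)$, put $\nu_q=\sum_a(\sigma_a(\cdot-q_a)-\sigma_a)$. The first equation of (1.1) is now coupled to

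$$-\Delta V=4\pi(\rho_\gamma-\rho_0-\nu_q),\qquad m_a\ddot q_a=\int\sigma_a(x-q_a)\nabla(V_0+V)\,dx.\tag{1.4}$$

**Theorem 1.6.** *Under these hypotheses and Assumption 1.1, for all $\gamma^0\in\mathbb E$ and $q(0),\dot q(0)\in\ell^2$, the coupled system has a unique global solution $\gamma\in C(\mathbb R;\mathbb E)$, $q\in C^2(\mathbb R;\ell^2)$.*

### 1.5. Outline of the paper

Section 2 collects the properties of the energy space and of the nonlinearity. Theorems 1.3 and 1.4 are proved in Section 3, Theorem 1.6 in Section 4, and Theorem 1.5 in Section 5.

### 1.6. Notations

We write $\|\cdot\|_{\rm op}$ for the operator norm and $\|\cdot\|_2$ for the $L^2$ norm. For operators, $\|\cdot\|_2$ is the Hilbert–Schmidt norm. Operators on $L^2$ act on each orbital. We set $\bar a\cdot b=\sum_n\bar a_nb_n$ and $(a,b)=\operatorname{Re}\int\bar a\cdot b$, and use the same bracket for kernels and for the $H^{-1}$–$H^1$ duality.

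The norm of $H^k_{\rm ul}$ is $\sup_z\|\cdot\|_{H^k(B(z,1))}$. The space $\mathcal Y$ consists of the operators $T:\mathfrak h\to L^2$ with

$$\|T\|_{\mathcal Y}=\|T\|_{\rm op}+\|\nabla T\|_{\rm op}+\|T\|_{H^2_{\rm ul}}<\infty .$$

This norm controls $\|T\|_\infty$. The Fourier multiplier $\mathbf 1_{|k|\le1}$ is denoted by $P$. Unless stated otherwise, constants depend only on $V_0,\gamma_0,\kappa$.

## 2. The energy space and the linear propagator

Sobolev's inequality on unit balls gives

$$\|fT\|_2\le C\|f\|_{H^1}\|T\|_{H^1_{\rm ul}},\qquad\|fT\|_{H^1}\le C\|f\|_{H^2}\|T\|_{H^1_{\rm ul}}.\tag{2.1}$$

For $\phi\in\mathcal B$ and every $j$, the Fourier support gives

$$\|\hat\phi\|_1+\|\nabla\phi\|_{H^j}\le C_j\|\nabla\phi\|_2.\tag{2.2}$$

### 2.1. The exchange operator

Since $(\nabla_x+\nabla_y)|x-y|^{-1}=0$, we have

$$\nabla X_R=X_R\nabla+X_{[\nabla,R]}.\tag{2.3}$$

**Lemma 2.1.** *Let $R$ be a bounded operator with a kernel, and let $r(x)=\|R(x,\cdot)\|_2$. Then*

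$$\|X_R\|_{\rm op}\le C(\|R\|_{\rm op}+\|r\|_\infty),\qquad\|X_R\|_2\le2\|\nabla R\|_2,\tag{2.4}$$

$$|X_RT(x)|\le Cr(x)(\|T\|_{\rm op}+\|T\|_\infty),\qquad|X_Ru(x)|\le2r(x)\|\nabla u\|_2.\tag{2.5}$$

*If $Q$ has its kernel in $H^1(\mathbb R^6)$, then*

$$\|X_QT\|_{H^1}\le C\|Q\|_{H^1}\|T\|_{\mathcal Y},\qquad\|X_Qu\|_{H^1}\le C\|Q\|_{H^1}\|u\|_{H^1}.\tag{2.6}$$

*Proof.* Write $|z|^{-1}=w_1+w_2$, where $w_1=e^{-|z|}/|z|\in L^2$. The function $w_2$ is the Fourier transform of a probability measure $\mu$.

The part of $X_R$ coming from $w_2$ is $\int e^{ik\cdot x}Re^{-ik\cdot x}d\mu(k)$, whose norm is at most $\|R\|_{\rm op}$. The part coming from $w_1$, applied to $f$, is pointwise at most $r\,(w_1^2*|f|^2)^{1/2}$. This proves the first bound in (2.4). The second is Hardy's inequality in $x$.

For the first bound in (2.5), we treat $w_1$ in the same way. For $w_2$ we apply $\sum_n|\int FT_n|^2\le\|T\|^2_{\rm op}\|F\|_2^2$ to $F=w_2(x-\cdot)R(x,\cdot)$. The second bound in (2.5) follows from the Cauchy–Schwarz and Hardy inequalities.

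For (2.6) we use (2.3). The terms containing $X_{[\nabla,Q]}$ are bounded by (2.5), and the others by $\|X_Q\|_2$ times $\|\nabla T\|_{\rm op}$ or $\|\nabla u\|_2$. ∎

### 2.2. Action of the linear propagator on the reference state

Let $\Psi(t)=e^{-ith_0}\Psi_0$. By (A2), $\Psi(t)=\Psi_0\mathcal V(t)$ with the unitary group $\mathcal V(t)=e^{-ith_0}\oplus1$. In particular $\Psi\Psi^*=\gamma_0$.

**Lemma 2.2.** *We have $\Psi\in C^1(\mathbb R;\mathcal Y)$, and $\Psi,\partial_t\Psi$ are bounded in $\mathcal Y$. The operator $X_0$ is bounded on $H^1$.*

*Proof.* An operator that is bounded from $\mathfrak h$ into $H^2\subset L^\infty$ is a bounded $\ell^2$-valued function. So if $\langle h_0\rangle^2T$ is bounded, then $|T|$ and $|h_0T|$ are bounded functions. By (2.5),

$$\Delta T=V_0T-\kappa X_0T-h_0T\in L^2_{\rm ul}.$$

The interior elliptic estimate yields $\|T\|_{\mathcal Y}\le C\|\langle h_0\rangle^2T\|_{\rm op}$. By (A2), $\langle h_0\rangle^2\Psi(t)$ and its first two time derivatives are bounded in operator norm. This proves the first claim.

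The operator $\gamma_0\nabla=\Psi_0(\Psi_0^*\nabla)$ is bounded from $L^2$ into $H^2$. Hence $X_{\gamma_0\nabla}$ is bounded by (2.4), and so is its adjoint $-X_{\nabla\gamma_0}$. We conclude by (2.3). ∎

The next lemma is needed only for uniqueness.

**Lemma 2.3.** *If $f\in W^{2,\infty}$ and $\nabla f\in H^2$, then $\|[X_0,f]T\|_{H^1}\le C\|\nabla f\|_{H^2}\|T\|_{\mathcal Y}$.*

*Proof.* By (2.3),

$$\nabla[X_0,f]T=[X_{[\nabla,\gamma_0]},f]T+[X_0,\nabla f]T+[X_0,f]\nabla T .$$

It therefore suffices to prove $\|[X_R,f]\|_2\le C\|\nabla f\|_{H^1}$ for $R\in\{\gamma_0,\nabla\gamma_0,\gamma_0\nabla\}$.

Let $m$ be the Hardy–Littlewood maximal function of $|\nabla f|$. Then $|f(x)-f(y)|\le C|x-y|(m(x)+m(y))$ by [Ha], and $\|m\|_{H^1}\le C\|\nabla f\|_{H^1}$ by [Ki]. So the kernel of $[X_R,f]$ is at most $C|R(x,y)|(m(x)+m(y))$.

Both $\|R(x,\cdot)\|_2$ and $\|R(\cdot,x)\|_2$ are at most $C(|\Psi_0|+|\nabla\Psi_0|)(x)$. The claim follows from (2.1). ∎

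### 2.3. The structure of the energy space

**Proposition 2.4.** *Let $0\le\gamma=\gamma_0+R\le1$. Then $\gamma\in\mathbb E$, with $\phi=0$, in each of the following cases.*

1. *$\langle\nabla\rangle R\langle\nabla\rangle$ is trace class.*
2. *$\gamma_0$ is a projector, $\rho_R\in\dot H^{-1}$, and $\operatorname{tr}\langle h_0\rangle^{1/2}(R^{++}-R^{--})\langle h_0\rangle^{1/2}<\infty$. Here $R^{--}=\gamma_0R\gamma_0$ and $R^{++}=(1-\gamma_0)R(1-\gamma_0)$.*

The second class is the one used for insulators in [CDL, CS].

*Proof.* (1) Write $R=R_+-R_-$ with $R_\pm\ge0$ and $\langle\nabla\rangle\sqrt{R_\pm}$ Hilbert–Schmidt. Let $\psi'=(\sqrt{\gamma_0},\sqrt{R_+})$, so that $R_-\le\psi'\psi'^*$. By Douglas' lemma [Do], $\sqrt{R_-}=\psi'c$ for a contraction $c$.

Set $\psi=\psi'\sqrt{1-cc^*}$. Then $\psi\psi^*=\gamma$. Since $(1-\sqrt{1-s})^2\le s$ on $[0,1]$, we have $(\psi-\psi')(\psi-\psi')^*\le R_-$. Thus $\psi-\Psi_0\in H^1$. Finally, $\rho_R\in L^1\cap L^3\subset\dot H^{-1}$.

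(2) Take $\psi=(\sqrt\gamma,0)$ and $u=\sqrt\gamma-\gamma_0$. Then $(u^2)^{++}=R^{++}$. Since $\sqrt\gamma\ge\gamma$, we also have $(u^2)^{--}\le-R^{--}$. Hence $\langle h_0\rangle^{1/2}u$ is Hilbert–Schmidt. ∎

### 2.4. The nonlinearity

For $(t,\phi,u)\in\mathbb R\times\mathcal B\times H^1$, we introduce

$$A=\nabla\phi,\qquad\Phi=e^{-i\phi}\Psi(t),\qquad\Xi=e^{-i\phi}\nabla\Psi(t),\qquad\psi=\Phi+u,$$

$$K=\nabla\psi-\Xi=\nabla u-iA\Phi.$$

The transformed reference state and the deviation from it are

$$\Gamma=\Phi\Phi^*=e^{-i\phi}\gamma_0e^{i\phi},\qquad Q=\psi\psi^*-\Gamma=u\psi^*+\Phi u^* .$$

The relative density, the short-wave part of its potential, and the relative current are

$$\rho=|\psi|^2-\rho_0=2\operatorname{Re}\bar\Phi\cdot u+|u|^2,\qquad U=4\pi(-\Delta)^{-1}(1-P)\rho,$$

$$J=2\operatorname{Im}(\bar\psi\cdot\nabla\psi-\bar\Psi\cdot\nabla\Psi)=2\operatorname{Im}(\bar\psi\cdot K+\bar u\cdot\Xi).$$

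Finally, we set

$$N=i\operatorname{div}(A\Phi)+iA\cdot\Xi+U\psi-\kappa X_\Gamma u-\kappa X_Q\psi.\tag{2.7}$$

**Lemma 2.5.** *The maps sending $(t,\phi,u)$ to $Q\in H^1(\mathbb R^6)$, $\rho\in L^2$, $U\in H^2$, $J\in L^1+L^2$ and $N\in H^1$ are $C^1$. They and their derivatives are bounded when $(\phi,u)$ stays bounded, uniformly in $t$.*

*Proof.* By (2.2) and Lemma 2.2, the same is true of $e^{\pm i\phi}\in W^{2,\infty}$, $A\in H^3$, $\Phi\in\mathcal Y$ and $\Xi\in H^1_{\rm ul}$. Each map in the statement is a sum of bounded real-multilinear expressions in these and $u$:

- $Q$ is self-adjoint and $\nabla Q=(\nabla u)\psi^*+(\nabla\Phi)u^*$ is Hilbert–Schmidt.
- For $\rho$ and $U$ we use $H^1\subset L^4$.
- In $J$, the terms $\bar\Phi\cdot K$ and $\bar u\cdot\Xi$ are in $L^2$, and $\bar u\cdot K$ is in $L^1$.
- The first three terms of $N$ are covered by (2.1). For the fourth we use $X_\Gamma=e^{-i\phi}X_0e^{i\phi}$ and Lemma 2.2, and for the fifth (2.6). ∎

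For $\gamma\in\mathbb E$ we have $V=W+U$ with $W=PV\in\mathcal B$, and $X_\gamma=X_\Gamma+X_Q$. Therefore $V-\kappa X_\gamma$ is bounded on $L^2$ and on $H^1$. It is norm continuous along curves in $C(I;\mathbb E)$, as claimed in Section 1.2.

We will use the following identity. If $\partial_t\phi=W$, then

$$i\partial_t\Phi=(H+W-\kappa X_\Gamma)\Phi-i\operatorname{div}(A\Phi)-iA\cdot\Xi.\tag{2.8}$$

Indeed, $i\partial_t\Phi=W\Phi+e^{-i\phi}H\Psi-\kappa X_\Gamma\Phi$. Moreover, $\nabla\Phi=\Xi-iA\Phi$ gives $H\Phi-e^{-i\phi}H\Psi=i\operatorname{div}(A\Phi)+iA\cdot\Xi$.

## 3. Well-posedness

### 3.1. Local well-posedness

The long-wave potential is not a continuous function of $u\in H^1$. We therefore treat it as a further unknown and study

$$i\partial_tu=Hu+Wu+N,\qquad\partial_t\phi=W,\qquad\partial_tW=-4\pi(-\Delta)^{-1}P\operatorname{div}J.\tag{3.1}$$

Given a representation $(\phi^0,u^0)$ of $\gamma^0\in\mathbb E$, the data are $(u^0,\phi^0,PV(0))$.

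*Proof of Theorem 1.3.*

**Local existence.** The group $e^{-itH}$ is bounded and strongly continuous on $H^1$, the form domain of $H$. The operator $(-\Delta)^{-1}P\operatorname{div}$ maps $L^1+L^2$ into $\mathcal B$.

By Lemma 2.5 and the contraction principle, (3.1) has a unique maximal solution in $C(I;H^1\times\mathcal B\times\mathcal B)$. Its existence time is bounded below in terms of the norm of the data, and it continues as long as this norm stays bounded. Two bounded solutions depend on their data in a Lipschitz way, by Gronwall's lemma.

Let $\gamma=\psi\psi^*$. Adding (2.8) to the equation for $u$ gives

$$i\partial_t\psi=(H+W+U-\kappa X_\gamma)\psi\tag{3.2}$$

for each orbital, in $C(H^1)\cap C^1(H^{-1})$. Hence $\psi(t)=\mathcal U(t)\psi(0)$, where $\mathcal U$ is the unitary propagator of (3.2). In particular,

$$\|\psi\|_{\rm op}\le1,\qquad\|u\|_{\rm op}\le2.\tag{3.3}$$

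It remains to identify $W+U$ with the Coulomb potential. Summing the local mass identities of the orbitals, we get

$$\partial_t|\psi|^2+2\operatorname{div}\operatorname{Im}\bar\psi\cdot\nabla\psi=-2\kappa\operatorname{Im}\bar\psi\cdot X_\gamma\psi .$$

The right side vanishes, because $\bar\psi\cdot X_\gamma\psi(x)=\int|\gamma(x,y)|^2|x-y|^{-1}dy$ is real. Subtracting the same identity for $\Psi$ yields

$$\partial_t\rho+\operatorname{div}J=0.\tag{3.4}$$

By (3.1) and (3.4), $\Delta W+4\pi P\rho$ is constant in time, and it vanishes initially. Thus $V=W+U$ solves $-\Delta V=4\pi\rho$, and $\rho\in C(I;\dot H^{-1})$.

Finally, $(\phi,u\mathcal V(t)^*)$ is a continuous representation of $\gamma$, with the same norms as $(\phi,u)$. This proves (1) and (3).

**Uniqueness.** Let $\gamma\in C(I;\mathbb E)$ be any solution with datum $\gamma^0$. Let $(\phi',u')$ be a continuous representation of it, with associated operators $\Gamma',Q'$. Let $V$ be its potential, $W=PV$ and $U=V-W$.

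Define $\phi=\phi^0+\int_0^tW$, and then $A,\Phi,\Xi,\Gamma$ as in Section 2.4. We have

$$(X_\gamma-X_\Gamma)\Phi=X_{Q'}\Phi+e^{-i\phi'}[X_0,e^{i(\phi'-\phi)}]\Psi ,$$

which belongs to $C(I;H^1)$ by (2.6) and Lemma 2.3. So the linear problem

$$i\partial_tu=(H+V-\kappa X_\gamma)u+i\operatorname{div}(A\Phi)+iA\cdot\Xi+U\Phi-\kappa(X_\gamma-X_\Gamma)\Phi,\qquad u(0)=u^0,$$

has a solution $u\in C(I;H^1)$.

By (2.8), $\psi=\Phi+u$ solves $i\partial_t\psi=(H+V-\kappa X_\gamma)\psi$. Hence $\psi(t)=\mathcal U(t)\psi(0)$ and $\psi\psi^*=\gamma$. Consequently $u$ solves the first equation of (3.1). Moreover (3.4) holds, which gives the third equation. Uniqueness for (3.1) proves (2). ∎

### 3.2. Global well-posedness

Formally, the next functional comes from (1.2) by removing the terms linear in $(\phi,u)$, which need not be finite, and the long-wave field energy:

$$\mathcal G=\|K\|_2^2+2(iA\cdot\Xi,u)+(V_0u,u)-\kappa(X_\Gamma u,u)+\frac1{8\pi}\|\nabla U\|_2^2-\frac\kappa2(X_Q,Q).$$

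It is a $C^1$ function of $(t,\phi,u)$. For a constant $C_0$ to be chosen, we define

$$\mathcal M=\mathcal G+\frac1{8\pi}\|\nabla W\|_2^2+C_0\big(\|u\|_2^2+\|A\|_2^2\big).$$

Below, $(u,\phi,W)$ is the maximal solution of (3.1) constructed above, and $\mathcal E=\mathcal E(\phi,u)$. Note that $\|\nabla V\|_2^2=\|\nabla W\|_2^2+\|\nabla U\|_2^2$ and $\|U\|_2\le\|\nabla U\|_2$.

**Lemma 3.1.** *If $C_0$ is large enough, then $C^{-1}\mathcal E\le\mathcal M\le C\mathcal E$. The constants do not depend on the solution.*

*Proof.* We have $|\Phi|=|\Psi|$ and $|\Xi|=|\nabla\Psi|$. By (2.1) and (2.2),

$$\|K-\nabla u\|_2+\|A\cdot\Xi\|_2\le C\|A\|_2.\tag{3.5}$$

Next, $\nabla Q=(\nabla u)\psi^*+\Xi u^*-i(A\Phi)u^*$. In the last term we put $A\Phi$ in the Hilbert–Schmidt norm and $u$ in the operator norm. By (3.3),

$$\|Q\|_2\le2\|u\|_2,\qquad\|\nabla Q\|_2\le C(\|u\|_{H^1}+\|A\|_2).\tag{3.6}$$

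With (2.4), this gives

$$0\le(X_Q,Q)\le C(\|u\|_{H^1}+\|A\|_2)\|u\|_2 .$$

Moreover, $|(X_\Gamma u,u)|\le C\|u\|_2^2$ and $|(V_0u,u)|\le\frac18\|\nabla u\|_2^2+C\|u\|_2^2$.

These bounds yield $\mathcal M\le C\mathcal E$. By Young's inequality they also yield

$$\mathcal G\ge\tfrac14\|\nabla u\|_2^2+\tfrac1{8\pi}\|\nabla U\|_2^2-C(\|u\|_2^2+\|A\|_2^2),$$

and the lower bound follows. ∎

**Lemma 3.2.** *Let $\Phi_*=e^{-i\phi}\partial_t\Psi$ and $\Xi_*=e^{-i\phi}\nabla\partial_t\Psi$. Then*

$$\frac d{dt}\Big(\mathcal G+\frac1{8\pi}\|\nabla W\|_2^2\Big)=-2(K,iA\Phi_*)+2(iA\cdot\Xi_*,u)+2(U\Phi_*-\kappa X_Q\Phi_*,u),\tag{3.7}$$

$$\frac d{dt}\|u\|_2^2=-2(K,A\Phi)+2(A\cdot\Xi,u)+2(U\Phi-\kappa X_Q\Phi,iu).\tag{3.8}$$

*Proof.* **Step 1: the Hamiltonian structure.** Regard $\phi(t)$ as given, so that $\mathcal G=\mathcal G(t,u)$ and $N=N(t,u)$.

A variation $\eta\in H^1$ of $u$ changes $\rho$ by $2\operatorname{Re}\bar\psi\cdot\eta$ and $Q$ by $\eta\psi^*+\psi\eta^*$, to first order. Also $\frac1{8\pi}\|\nabla U\|_2^2=\frac12\int U\rho$ and $-\operatorname{div}K=-\Delta u+i\operatorname{div}(A\Phi)$. Therefore

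$$d_u\mathcal G[\eta]=2(Hu+N,\eta).$$

Let $S_\varepsilon=(1+\varepsilon(H+c))^{-1}$, where $H+c\ge1$. Then $u_\varepsilon=S_\varepsilon u$ belongs to $C^1(I;H^1)$, and

$$\partial_tu_\varepsilon=-i\big(Hu_\varepsilon+N(u_\varepsilon)\big)-if_\varepsilon,\qquad f_\varepsilon=S_\varepsilon\big(N(u)+Wu\big)-N(u_\varepsilon).$$

The first term does not contribute to $\frac d{dt}\mathcal G(t,u_\varepsilon)$, because $(a,ia)=0$. As $\varepsilon\to0$, we have $u_\varepsilon\to u$ and $f_\varepsilon\to Wu$ in $H^1$, locally uniformly in time. Hence

$$\frac d{dt}\mathcal G=\partial_t\mathcal G+d_u\mathcal G[-iWu].$$

Since $\partial_t\phi=W$, the right side is the time derivative of $\mathcal G$ with $v=e^{i\phi}u$ held fixed.

**Step 2: the explicit time dependence.** In terms of $v$,

$$\begin{aligned}\mathcal G={}&\|\nabla v-iA(\Psi+v)\|_2^2+2(iA\cdot\nabla\Psi,v)+\big((V_0-\kappa X_0)v,v\big)\\&+\frac1{8\pi}\|\nabla U\|_2^2-\frac\kappa2(X_{\tilde Q},\tilde Q),\end{aligned}$$

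where $\rho=2\operatorname{Re}\bar\Psi\cdot v+|v|^2$ and $\tilde Q=v\Psi^*+\Psi v^*+vv^*$. Time enters only through $\Psi$ and $A$.

Differentiating $\Psi$ produces the right side of (3.7). Differentiating $A$, with $\partial_tA=\nabla W$, produces

$$-2(K,i\nabla W\,\psi)+2(i\nabla W\cdot\Xi,u)=-\int\nabla W\cdot J .$$

By the third equation of (3.1), $\frac d{dt}\frac1{8\pi}\|\nabla W\|_2^2=\int\nabla W\cdot J$. These two terms cancel, and (3.7) follows.

**Step 3: the $L^2$ norm.** We have $\frac d{dt}\|u\|_2^2=2(N,iu)$. The terms $Uu$, $X_\Gamma u$ and $X_Qu$ of $N$ drop out by self-adjointness. Furthermore,

$$(i\operatorname{div}(A\Phi),iu)=-(A\Phi,\nabla u)=-(A\Phi,K),$$

because $(A\Phi,iA\Phi)=0$. This gives (3.8). ∎

*Proof of Theorem 1.4.* By Lemma 2.2, $\Phi$ and $\Phi_*$ are bounded in $L^\infty$ and in operator norm, uniformly in $t$ and $\phi$. By (2.5) and (3.6),

$$\|X_Q\Phi\|_2+\|X_Q\Phi_*\|_2\le C\|u\|_2 .$$

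As in (3.5), $\|A\cdot\Xi_*\|_2\le C\|A\|_2$. So every term on the right of (3.7) and (3.8) is at most $C\mathcal E$ in absolute value. The same holds for $\frac d{dt}\|A\|_2^2=2\int A\cdot\nabla W$.

Lemma 3.1 now gives $|\frac d{dt}\mathcal M|\le C\mathcal M$, and therefore

$$\mathcal E(\phi(t),u(t))\le Ce^{C|t|}\mathcal E(\phi^0,u^0).$$

The left side controls the norm of $(u,\phi,W)$ in $H^1\times\mathcal B\times\mathcal B$. Hence the solution of (3.1) is global, and the Lipschitz bound holds on every bounded interval. Taking the infimum over the representations of $\gamma^0$ completes the proof. ∎

## 4. Moving nuclei

*Proof of Theorem 1.6.* Set

$$J_\nu=\sum_a\dot q_a\,\sigma_a(\cdot-q_a),\qquad G_a(y)=\int V_0\,\big(\sigma_a-\sigma_a(\cdot-y)\big)\,dx .$$

Then $\partial_t\nu_q=-\operatorname{div}J_\nu$, and Newton's equation reads

$$m_a\ddot q_a=-\nabla G_a(q_a)+\int\sigma_a(x-q_a)\nabla V\,dx.\tag{4.1}$$

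We have $G_a(0)=0$, and $\nabla G_a(0)=0$ by the equilibrium condition. Moreover $|\nabla^2G_a|\le C$ uniformly, so that $|G_a(y)|\le C|y|^2$. In this section, constants also depend on the nuclei.

**Local existence and uniqueness.** For $q$ in a bounded subset of $\ell^2$, the supports of the functions $\sigma_a(\cdot-sq_a)$, $0\le s\le1$, have bounded overlap. It follows that:

- $q\mapsto\nu_q$ is $C^1$ with values in $L^2$, and Lipschitz on bounded sets.
- $\nu_q=-\operatorname{div}\sum_aq_a\int_0^1\sigma_a(\cdot-sq_a)\,ds$ depends continuously on $q$ in $\dot H^{-1}$.
- $J_\nu\in L^2$ and the right side of (4.1), as an element of $\ell^2$, are Lipschitz on bounded sets of $(q,\dot q,\nabla V)\in\ell^2\times\ell^2\times L^2$.

We replace $\rho$ by $\rho-\nu_q$ in the definition of $U$, replace $J$ by $J-J_\nu$ in (3.1), and append (4.1) with $V=W+U$. The contraction principle applies in $H^1\times\mathcal B^2\times\ell^2\times\ell^2$.

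Since $\partial_t(\rho-\nu_q)+\operatorname{div}(J-J_\nu)=0$, the constraint $-\Delta W=4\pi P(\rho-\nu_q)$ propagates. The existence and uniqueness arguments of Section 3.1 then apply as they stand.

**Global existence.** The functional $\mathcal G$ now depends on $q$ through $U$. This adds $-\int U\partial_t\nu_q=-\int\nabla U\cdot J_\nu$ to the right side of (3.7). The new equation for $W$ adds $-\int\nabla W\cdot J_\nu$. On the other hand, (4.1) gives

$$\frac d{dt}\sum_a\Big(\frac{m_a}2|\dot q_a|^2+G_a(q_a)\Big)=\int\nabla V\cdot J_\nu ,$$

which cancels both terms. Let

$$\mathcal M'=\mathcal M+\sum_a\Big(\frac{m_a}2|\dot q_a|^2+G_a(q_a)+C_0|q_a|^2\Big).$$

The estimates of Section 3.2 used nothing about $U$ beyond $\|U\|_2\le\|\nabla U\|_2$. So for large $C_0$, the functional $\mathcal M'$ is comparable to

$$\|u\|_{H^1}^2+\|A\|_2^2+\|\nabla V\|_2^2+\|q\|_{\ell^2}^2+\|\dot q\|_{\ell^2}^2,$$

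and $|\frac d{dt}\mathcal M'|\le C\mathcal M'$. The solution is therefore global. ∎

## 5. Plasma oscillations

*Proof of Theorem 1.5.* By Proposition 2.4 we may solve (3.1) with $\phi^0=0$. The initial values $\rho(0)$ and $J(0)$ are the density and the current of $R$, so they belong to $L^1$. The kernel of $\gamma_0$ has the form $\gamma_0(x-y)$, with $\gamma_0(\cdot)\in L^2\cap L^\infty$. The matrix $\bar\Xi\otimes\Xi$ is constant. We fix $T$, take $|t|\le T$, and let constants depend on $T$ and on the solution.

**Step 1: the density oscillates.** Write (3.2) as $i\partial_t\psi+\Delta\psi=f$, where $f=V\psi-\kappa X_\gamma\psi\in C(H^1_{\rm loc})$. The local momentum identity holds by mollification, with force density

$$2\operatorname{Re}(\bar f\cdot\nabla\psi-\bar\psi\cdot\nabla f)=-2|\psi|^2\nabla V+2\kappa\int\nabla w(x-y)|\gamma(x,y)|^2dy,\qquad w(z)=|z|^{-1}.$$

The last integral converges in $L^1_{\rm loc}$ by Hardy's inequality. Combining this with (3.4), we find for real $\zeta\in C_c^\infty$ that

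$$\begin{aligned}\frac{d^2}{dt^2}\int\rho\zeta={}&4\int\nabla^2\zeta:\operatorname{Re}(\nabla\bar\psi\otimes\nabla\psi)-\int\rho\,\Delta^2\zeta-2\int(\rho_0+\rho)\nabla V\cdot\nabla\zeta\\&+\kappa\iint\big(\nabla\zeta(x)-\nabla\zeta(y)\big)\cdot\nabla w(x-y)\,|\gamma(x,y)|^2 .\end{aligned}$$

The term containing $\rho_0$ equals $-\omega^2\int\rho\zeta$. We claim that all the other terms are at most $C\|\Delta\zeta\|_{H^2}$. This norm controls $\|\nabla^2\zeta\|_2$, $\|\nabla^2\zeta\|_\infty$ and $\|\Delta^2\zeta\|_2$.

- In the first term we may subtract the constant $\bar\Xi\otimes\Xi$. What remains is bounded by $C(|K|+|K|^2)\in L^2+L^1$.
- In the second term, $\rho\in L^2$.
- In the third term, $-4\pi\rho\nabla V=\operatorname{div}\big(\nabla V\otimes\nabla V-\frac12|\nabla V|^2I\big)$ is the divergence of an $L^1$ tensor.
- In the last term we expand $|\gamma|^2=|\gamma_0(x-y)|^2+2\operatorname{Re}\bar\Gamma Q+|Q|^2$. The first piece contributes zero by translation invariance. For the others we use
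$$|\nabla\zeta(x)-\nabla\zeta(y)|\,|\nabla w(x-y)|\le w(x-y)\int_0^1|\nabla^2\zeta(y+s(x-y))|\,ds .$$
They contribute at most $C\|w\gamma_0\|_{L^2(\mathbb R^3)}\|Q\|_2\|\nabla^2\zeta\|_2+C(X_Q,Q)\|\nabla^2\zeta\|_\infty$.

This proves the claim. Solving the resulting forced oscillator equation, we see that

$$\tilde\rho=\rho(t)-\rho(0)\cos\omega t+\operatorname{div}J(0)\,\frac{\sin\omega t}\omega$$

satisfies $|\langle\tilde\rho,\zeta\rangle|\le C\|\Delta\zeta\|_{H^2}$. By duality, $|k|^{-2}\hat{\tilde\rho}$ is bounded in $L^2(|k|\le1)$.

Since $\hat J(0)$ is bounded and $|k|^{-1}\in L^2(|k|\le1)$, it follows that $W(t)-W(0)\cos\omega t$ is bounded in $L^2$. Integrating in time gives

$$\phi(t)-\frac{\sin\omega t}\omega\,W(0)\in L^2.\tag{5.1}$$

**Step 2: the Hilbert–Schmidt criterion.** Since $Q$ is Hilbert–Schmidt, $\gamma(t)-\gamma_0$ is Hilbert–Schmidt if and only if

$$\iint|e^{i\phi(x)}-e^{i\phi(y)}|^2\,|\gamma_0(x-y)|^2\,dx\,dy<\infty .$$

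By (2.2), $\phi$ is bounded and $|\phi|\le1$ outside some ball. The region where $x$ or $y$ lies in this ball contributes a finite amount. Hence we may replace $|e^{i\phi(x)}-e^{i\phi(y)}|$ by $|\phi(x)-\phi(y)|$ in the condition.

By Plancherel's theorem, $\int|e^{ik\cdot z}-1|^2|\gamma_0(z)|^2dz$ is a constant multiple of the volume of the symmetric difference of the Fermi ball and its translate by $k$. For $|k|\le1$ this is comparable to $|k|$. The condition thus becomes

$$\int|k|\,|\hat\phi(t,k)|^2dk<\infty.\tag{5.2}$$

The function $\hat\rho(0,\cdot)$ is continuous, and it does not vanish at $k=0$ because $\operatorname{tr}R\ne0$. So $|\hat W(0,k)|$ is comparable to $|k|^{-2}$ near the origin, and $\int|k||\hat W(0,k)|^2dk=\infty$. By (5.1), condition (5.2) holds if and only if $\sin\omega t=0$. ∎
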